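# Which distributions are determined by their halfspace depth?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every log-concave probability measure on $\mathbb R^d$ is determined by its halfspace (Tukey) depth among all probability measures. No symmetry or smoothness is assumed. The result is sharp in Borell's scale: for $d\ge2$ and every $s<0$, two distinct $s$-concave measures can have the same depth. Light tails alone do not suffice either: we construct distinct compactly supported densities, of any prescribed finite smoothness, with the same depth. This answers two questions of Nagy, Schütt and Werner. We deduce corresponding results for the angular halfspace depth on the sphere.

## 1. Introduction

Throughout, $d\ge2$ and $H(u,p)=\{z\in\mathbb R^d:u\cdot z\ge p\}$. The halfspace depth of a finite Borel measure $P$ is
$$D_P(z)=\inf_{u\in S^{d-1}}P\big(H(u,u\cdot z)\big).$$
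A closed halfspace $H$ is *minimizing at* $z$ if $z\in\partial H$ and $P(H)=D_P(z)$. A probability measure $P$ is *determined by its depth* if every probability measure $Q$ with $D_Q=D_P$ equals $P$. No assumption is made on $Q$.

Depth is used as a multivariate substitute for the quantile function, both in $\mathbb R^d$ and on the sphere [15]. Whether it identifies the distribution is known as the characterization problem. Nagy calls it "perhaps the most fundamental problem in the theory of data depth" [14].

### Previous results

Laketa and Nagy [7] list three known positive cases.

* Measures on the line.
* Finitely supported measures, by Struyf and Rousseeuw [17], Koshevoy [6], and Laketa, Pokorný and Nagy [8].
* Measures all of whose Dupin floating bodies exist, for which the masses of all halfspaces can be read off from the depth regions [11]. This covers measures with smooth depth contours (Kong and Zuo [5]). It also covers centrally symmetric log-concave measures, by the theorem of Meyer–Reisner and Ball [9] and its extension by Bobkov [1].

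For a density with convex support, the third condition forces $\max D_P=1/2$, which is called halfspace symmetry. To my knowledge, no absolutely continuous law without this symmetry was known to be determined by its depth.

In the other direction, Nagy [13, 14] found distinct measures with equal depths. They are built from stable and related laws, and have no expectation. Nagy, Schütt and Werner therefore asked [11, Problem 12 of the arXiv version]:

1. Is the uniform distribution on a simplex determined by its depth?
2. Is the existence of the expectation sufficient for a distribution to be determined by its depth?

### New results

The answers are yes and no, respectively, and much more is true in both cases.

Call a probability measure *admissible* if it has a density $f$ such that $f^{-1/k}:\mathbb R^d\to(0,\infty]$ is convex for some $k>d+1$. Such a measure is $s$-concave in the sense of Borell [2], with $s=-1/(k-d)>-1$. Every full-dimensional log-concave measure is admissible. It also has an exponential moment, meaning that $\int e^{c|z|}\,dP<\infty$ for some $c>0$.

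**Theorem 1 (uniqueness).**

(a) *Every log-concave probability measure is determined by its depth. In particular, this holds for the uniform distribution on any convex body.*

(b) *Let $P$ be admissible with an exponential moment. If $Q_n$ are probability measures and $D_{Q_n}\to D_P$ pointwise, then $Q_n\to P$ weakly. In particular, $P$ is determined by its depth.*

Without symmetry, an open set of halfspaces is never minimizing, so the Cramér–Wold theorem does not apply. We instead combine a support theorem for the Radon transform with the following geometric result.

**Theorem 2 (monotonicity).** *Let $P$ be admissible, and let $\Omega$ be the interior of its support. Suppose $H(u,p_0)$ is minimizing at a point of $\Omega$. Then for every $p>p_0$ such that $\partial H(u,p)$ meets $\Omega$, the halfspace $H(u,p)$ is minimizing at a point of $\Omega$. The same statement holds with "minimizing" replaced in both places by "the unique minimizing halfspace".*

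If $P$ is centrally symmetric, all halfspaces through the centre are minimizing. Theorem 2 thus contains the Meyer–Reisner–Ball theorem and extends it to non-symmetric measures.

The next two theorems show that neither the tail hypothesis nor the shape hypothesis in Theorem 1(b) can be dropped.

**Theorem 3 (polynomial tails).**

(a) *Let $P$ have a density $f\ge c(1+|z|)^{-N}$ for some $c,N>0$, and suppose $\max D_P<1/2$. Then $P$ belongs to an infinite-dimensional convex family of probability measures with the same depth.*

(b) *For every $s<0$, there are distinct $s$-concave probability measures with positive $C^\infty$ densities and the same depth.*

Hence **the depth is injective on the class of $s$-concave probability measures if and only if $s\ge0$.**

**Theorem 4 (compact support).** *For every $d\ge2$ and $m\in\mathbb N$, there is an infinite-dimensional convex family of probability measures on $\mathbb R^d$ with the same depth. They all have $C^m$ densities, the same closed ball as their support, and the same moments up to order $m$.*

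For a probability measure on $S^d$, the angular halfspace depth $ahD_P(x)$ is the infimum of the masses of the closed hemispheres containing $x$ [15]. Adding an even density of integral zero changes no hemisphere mass. For positive densities, one can therefore hope to recover at most the odd part.

**Corollary 5 (the sphere).**

(a) *The uniform distribution on a spherical convex body contained in an open hemisphere is determined by $ahD$ among all probability measures on $S^d$.*

(b) *If $P$ has a density bounded away from zero and $\max ahD_P<1/2$, then $ahD_P$ does not even determine the odd part of $P$.*

(c) *For every $m$, there are distinct $C^m$ densities, compactly supported in an open hemisphere, with the same $ahD$.*

We do not classify all measures that are determined by their depth. We also do not decide whether Theorem 4 holds with $C^\infty$ densities.

## 2. Preliminaries

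If $z\in H$, then $D_P(z)\le P(H)$. If $P$ has a density, then $P(H(u,p))$ is continuous in $(u,p)$. In that case minimizing halfspaces exist, and $D_P$ is continuous, at most $1/2$, and vanishes at infinity.

### Dupin's centroid condition

Write $z=(x,y)\in\mathbb R^{d-1}\times\mathbb R$. For a density $f$, put
$$F(\theta,p)=\int_{\{y\ge p-\theta\cdot x\}}f,\qquad M_\gamma(\theta,p)=\int x^\gamma f(x,p-\theta\cdot x)\,dx\quad(|\gamma|\le2).$$
Suppose $f\le C(1+|z|)^{-k}$ with $k>d+1$. Suppose also that, for all $(\theta,p)$ near $0$, $f$ is continuous at almost every point of the hyperplane $y=p-\theta\cdot x$. By dominated convergence, the $M_\gamma$ are continuous near $0$. By Fubini's theorem, $F$ is $C^1$ there, with
$$\partial_pF=-M_0,\qquad \partial_{\theta_j}F=M_{e_j}.\tag{1}$$
If $\{y\ge0\}$ is minimizing at $0$, it follows that $M_{e_j}(0,0)=0$ for all $j$. In invariant form, this is Dupin's classical condition:
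$$H\text{ minimizing at }z\quad\Longrightarrow\quad\int_{\partial H}(w-z)f(w)\,dw=0.\tag{2}$$

### Convexity

Say that $g:\mathbb R^n\to[0,\infty)$ has *order* $k>0$ if $V=g^{-1/k}$ is convex. This property is preserved by composition with an affine map, and by multiplication with the indicator of a convex set. We use four further facts.

**(F1)** If $g$ has order $k>1$ and $\ell$ is affine, then $\ell_+g$ has order $k-1$.

Indeed, where $\ell>0$ we have $(\ell g)^{-1/(k-1)}=\ell\,(V/\ell)^{k/(k-1)}$. This expression is jointly convex in $(V,\ell)$ and increasing in $V$.

**(F2)** If $g$ has order $k>r$ on $\mathbb R^n\times\mathbb R^r$ and $\int g(\cdot,y)\,dy$ is finite, then this integral has order $k-r$.

This is the Borell–Brascamp–Lieb inequality [2, 3].

**(F3)** If $g$ has order $k$, is positive and differentiable at $w$, and $\nabla g(w)\cdot v=0$, then $g(w+tv)\le g(w)$ for all $t\in\mathbb R$.

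This holds because a critical point of the convex function $t\mapsto V(w+tv)$ is a minimum.

**(F4)** A probability density of order $k>d$ on $\mathbb R^d$ is at most $C(1+|z|)^{-k}$.

To see this, take a ball $B$ on which $V\le A<\infty$. The convex set $\{V\le A+1\}$ contains $B$ and has finite volume, so it is bounded. By convexity, $V\ge c|z|$ for large $|z|$. If $V(z)=t\le1$, then $V\le(1+A)t$ on $(1-t)z+tB$. Thus $t^{d-k}|B|\le(1+A)^k$, which bounds $V$ away from zero.

An admissible density is continuous off $\partial\Omega$. A hyperplane that meets the open convex set $\Omega$ meets $\partial\Omega$ in a $(d-1)$-dimensional null set. So (1) and (2) apply to all such hyperplanes. Let $\bar z(u,p)\in\Omega$ be the centroid of $f$ restricted to $\partial H(u,p)$.

**Lemma 6.** *Let $P$ be admissible.*

(a) *The map $\bar z$ is locally Lipschitz on the set of $(u,p)\in S^{d-1}\times\mathbb R$ whose hyperplane meets $\Omega$.*

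(b) *Almost every $z\in\Omega$ has a unique minimizing halfspace. The set $\{D_P=\max D_P\}$ is Lebesgue null.*

*Proof.* (a) Choose coordinates in which the given hyperplane is $\{y=0\}$ and $0\in\Omega$. For an orthant $O\subset\mathbb R^{d-1}$ and $|\gamma|\le2$, consider
$$p\longmapsto\int_O|x^\gamma|f(x,p-\theta\cdot x)\,dx.$$
By (F1) and (F2), this function has order $k-|\gamma|-(d-1)>0$. For $(\theta,p)$ near $0$, it is bounded above and below by positive constants. A bounded convex function is locally Lipschitz, with a constant controlled by its bound. Hence each $M_\gamma$ with $|\gamma|\le2$ is Lipschitz in $p$ near $0$, uniformly in $\theta$.

For fixed $x$, the operator $\partial_{\theta_j}+x_j\partial_p$ annihilates $f(x,p-\theta\cdot x)$ in the sense of distributions. Therefore
$$\partial_{\theta_j}M_\gamma=-\partial_pM_{\gamma+e_j}\qquad(|\gamma|\le1).$$
So the continuous functions $M_0$ and $M_{e_j}$ have bounded distributional gradients near $0$, and are Lipschitz there. The centroid has coordinates $x_j=M_{e_j}/M_0$ and $y=p-\theta\cdot x$, and $M_0>0$.

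(b) By (1), $P(H(u,u\cdot z))$ is $C^1$ on $S^{d-1}\times\Omega$. Its gradient in $z$ is a strictly negative multiple of $u$. Hence $D_P$ is locally Lipschitz on $\Omega$, and so differentiable almost everywhere. At a point of differentiability, $\nabla D_P$ equals that gradient for every minimizing $u$. Thus $u$ is unique and $\nabla D_P\ne0$. Finally, $D_P$ is positive on $\Omega$ and zero elsewhere, so its maximum is attained only on a null set. ∎

## 3. Proof of Theorem 2

The theorem reduces to a single-crossing property in the plane.

**Lemma 7.** *Let $(X,Y)$ have a density $\varphi$ of order $k>3$. Let $I$ be the interior of the support of $X$. For $a\in I$, define $b(a)$ and $e(a)$ by*
$$\Pr(Y\ge b(a))=\Pr(X\ge a),\qquad e(a)=\frac{\int y\,\varphi(a,y)\,dy}{\int\varphi(a,y)\,dy}.$$
*Let $a_0<a_1$ be in $I$. If $e(a_0)\le b(a_0)$, then $e(a_1)\le b(a_1)$. If $e(a_0)<b(a_0)$, then $e(a_1)<b(a_1)$.*

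*Proof.* The marginal densities $\varphi_X,\varphi_Y$ are continuous and positive in the interiors of their supports. So $b(\cdot)$ is well defined and $C^1$. Put
$$\Phi_1(a,b)=\mathbb E\big[(Y-b)_+\mathbf 1_{X<a}\big],\qquad \Phi_2(a,b)=\mathbb E\big[(b-Y)_+\mathbf 1_{X>a}\big].$$
These are finite by (F4). Since
$$\Phi_1(a,b)=\iint y_+\mathbf 1_{x<0}\,\varphi(x+a,y+b)\,dx\,dy,$$
(F1) and (F2) show that $\Phi_1$ has order $k-3$. The same holds for $\Phi_2$.

Both functions are $C^1$ on $I\times\mathbb R$. For example, $\partial_a\Phi_1=\int(y-b)_+\varphi(a,y)\,dy$ and $\partial_b\Phi_1=-\Pr(X<a,\,Y>b)$ are continuous by dominated convergence. The sum $\Phi=\Phi_1+\Phi_2$ satisfies
$$\partial_a\Phi=\varphi_X(a)\,(e(a)-b),\qquad \partial_b\Phi=\Pr(X>a)-\Pr(Y>b).$$
Thus $b(a)$ is the unique minimizer of $\Phi(a,\cdot)$. The function $h(a)=\min_b\Phi(a,b)$ is $C^1$ on $I$, and
$$h'(a)=\varphi_X(a)\,\big(e(a)-b(a)\big).\tag{3}$$

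*Claim: every critical point of $h$ is a global maximum.*

Let $h'(a_*)=0$, and put $b_*=b(a_*)$ and $w=(a_*,b_*)$. Then $\nabla\Phi(w)=0$, that is, $\nabla\Phi_1(w)=-\nabla\Phi_2(w)$.

The quadrants $\{x<a_*,\,y>b_*\}$ and $\{x>a_*,\,y<b_*\}$ have equal probability. If this probability were zero, the interior of the support would lie in the union of the other two open quadrants. Being connected, it would lie in one of them, contradicting $a_*\in I$. Hence $\Phi_1(w)>0$ and $\Phi_2(w)>0$.

Choose $v\ne0$ orthogonal to both gradients. Applying (F3) to $\Phi_1$ and $\Phi_2$ gives
$$\Phi(w+tv)\le\Phi(w)\qquad\text{for all }t\in\mathbb R.$$
The vector $v$ is not vertical, because $b_*$ is the unique minimizer of $\Phi(a_*,\cdot)$. So the line $w+\mathbb Rv$ meets every vertical line. Therefore $h(a)\le\Phi(w)=h(a_*)$ for all $a\in I$, which proves the claim.

If either assertion of the lemma failed, (3) would give $h'(a_0)\le0\le h'(a_1)$, with at least one inequality strict. Then $h$ would be non-constant on $[a_0,a_1]$, and its minimum over that interval would be attained at a critical point. This contradicts the claim. ∎

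*Proof of Theorem 2.* By (2), the point at which $H(u,p_0)$ is minimizing is $\bar z(u,p_0)$. Let $Z\sim P$, and let $v\ne\pm u$ be a unit vector. By (F2), the pair $(X,Y)=(u\cdot Z,\,v\cdot Z)$ has a density of order $k-(d-2)>3$. For this pair, $e(p)=v\cdot\bar z(u,p)$. So $e(p)\le b(p)$ says exactly that
$$P\big(H(v,\,v\cdot\bar z(u,p))\big)\ge P\big(H(u,p)\big),\tag{4}$$
and the strict inequalities correspond in the same way.

Inequality (4) holds at $p_0$, strictly in the case of a unique minimizer. By Lemma 7, it holds for $p>p_0$, again strictly in that case. For $v=-u$, (4) is strict because $P(H(u,p))<P(H(u,p_0))\le1/2$. Thus $H(u,p)$ is minimizing, respectively uniquely minimizing, at $\bar z(u,p)$. ∎

## 4. Proof of Theorem 1

Write $\mu_u$ for the image of a measure $\mu$ under $z\mapsto u\cdot z$. We need a support theorem in the tradition of Helgason [4], Strichartz [16] and Wiegerinck [18]. Its proof applies the classical device of differentiating in the direction, here at Lebesgue density points.

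**Lemma 8.** *Let $\mu$ be a finite signed measure such that $|\mu|$ has an exponential moment. There is a null set $\mathcal N\subset S^{d-1}$ with the following property. If $u\notin\mathcal N$ and $\mu_u$ vanishes on $(p,\infty)$, then $\mu$ vanishes on $\{u\cdot z>p\}$.*

*Proof.* For rational $r$, let $E_r$ be the closed set of directions $u$ such that $\mu_u$ vanishes on $(r,\infty)$. Let $\mathcal N$ consist of the points that belong to some $E_r$ without being density points of it. This set is null. It suffices to show that $\mu$ vanishes on $\{u\cdot z>r\}$ whenever $u$ is a density point of $E_r$.

Take $\psi\in C_c^\infty((r,\infty))$ and an integer $j\ge0$. Let $\Psi$ be the $j$-fold primitive of $\psi$ that vanishes near $-\infty$. It has polynomial growth and is supported in $[r+\eta,\infty)$ for some $\eta>0$. The function
$$G(v)=\int\Psi(v\cdot z)\,d\mu(z)$$
is smooth on $\mathbb R^d$. It vanishes at $\lambda u'$ for all $u'\in E_r$ and all $\lambda$ close to $1$. So its zero set has density one at $u$.

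It follows that all derivatives of $G$ vanish at $u$. Otherwise, the lowest-order nonzero Taylor term would make $G$ nonzero on a truncated open cone with vertex $u$. Taking derivatives of order $j$ gives
$$\int z^\gamma\,\psi(u\cdot z)\,d\mu(z)=0\qquad(|\gamma|=j).$$
Since $j$ is arbitrary, all moments of the signed measure $\psi(u\cdot z)\,d\mu$ vanish. Its Fourier transform is real analytic, so the measure is zero. As $\psi$ is arbitrary, the lemma follows. ∎

*Proof of Theorem 1(b).* Write $D=D_P$ and $\alpha^*=\max D$. Let $A\subset\Omega$ be any set of full measure in $\Omega$ whose points $z$ each have a unique minimizing halfspace $H_z=H(u_z,u_z\cdot z)$. Such sets exist by Lemma 6.

**Step 1. The interiors of the halfspaces $H_z$, with $z\in A$ and $D(z)<\alpha^*$, cover $\{D<\alpha^*\}$.**

Let $D(w)<\beta<\alpha^*$. Consider the points
$$z=(1-t)w+tw'\qquad\text{with }0<t<1,\quad D(w')>\beta,\quad 0<D(z)<\beta.$$
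They form an open subset of $\Omega$, which is nonempty by the intermediate value theorem. So one of them lies in $A$. For this $z$ we have $P(H_z)<\beta<D(w')$, and hence $w'\notin H_z$. Since $z\in\partial H_z$, the point $w$ lies in the interior of $H_z$.

We record a consequence. Let $w_0$ maximize $D$, let $v\neq0$, and apply Step 1 to $w=w_0+tv$ with $t$ large. The resulting halfspace contains $w$ but not $w_0$, so $u_z\cdot v>0$. By compactness of the sphere, there are finitely many such normals $u_1,\dots,u_J$ and a constant $c>0$ with
$$\max_j\,u_j\cdot v\ge c|v|\qquad\text{for all }v\in\mathbb R^d.\tag{5}$$

**Step 2. Suppose $H=H(u,u\cdot z)$ is the unique minimizing halfspace at $z\in\Omega$. Then there are unit vectors $v_n\to u$ such that $H_n=H(v_n,v_n\cdot z)$ satisfies $Q_n(H_n)\to P(H)$.**

Choose $v_n$ with $Q_n(H_n)\le D_{Q_n}(z)+1/n$. Then $Q_n(H_n)\to D(z)=P(H)$.

Suppose a subsequence of $(v_n)$ tends to $u'\ne u$. The vector $w=u'-u$ satisfies $u\cdot w<0<u'\cdot w$. For each $t>0$, the point $z+tw$ lies in $H_n$ for large $n$ in the subsequence. Hence $D(z+tw)\le D(z)$.

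On the other hand, let $v$ be the normal of a $P$-minimizing halfspace at $z+tw$. By continuity and uniqueness, $v\to u$ as $t\to0$. For small $t>0$ we therefore have $v\cdot w<0$, and
$$D(z+tw)=P\big(H(v,v\cdot z+t\,v\cdot w)\big)>P\big(H(v,v\cdot z)\big)\ge D(z).$$
The strict inequality holds because $z\in\Omega$. This contradiction shows that $v_n\to u$.

**Step 3. The sequence $(Q_n)$ is tight.**

Let $\varepsilon>0$. By Theorem 2, each $u_j$ is the normal of a halfspace of $P$-mass less than $\varepsilon$ that is uniquely minimizing at some $z_j\in\Omega$. For large $n$, Step 2 gives halfspaces through $z_j$ of $Q_n$-mass less than $\varepsilon$, with normals within $c/2$ of $u_j$. By (5), the complement of their union lies in a ball independent of $n$. That ball has $Q_n$-mass at least $1-J\varepsilon$.

It now suffices to prove that any weak subsequential limit $Q$ equals $P$. Put $\mu=Q-P$.

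**Step 4. For $z\in A$, the measure $\mu_{u_z}$ vanishes on $(u_z\cdot z,\infty)$.**

Let $H$ and $H_n$ be as in Step 2. Every compact subset of $\operatorname{int}H$ lies in $H_n$ for large $n$. Also, $Q_n(H)$ is at least the $Q_n$-depth of the point at which $H$ is minimizing. The portmanteau theorem therefore gives
$$Q(\operatorname{int}H)\le P(H)\le Q(H).$$
By Theorem 2, this applies to $H(u_z,p)$ for every $p\ge u_z\cdot z$ below the upper endpoint of the support of $P_{u_z}$. For all but countably many such $p$, it gives $Q(H(u_z,p))=P(H(u_z,p))$. These masses tend to zero as $p$ approaches the endpoint, so neither projection has mass at or beyond it. This proves Step 4.

In particular, the upper tails of $Q$ and $P$ agree in the directions $u_1,\dots,u_J$. By (5), $Q$ has an exponential moment, so Lemma 8 applies to $\mu$.

**Step 5. $Q=P$.**

Let $\mathcal N$ be the null set from Lemma 8. The set $\mathcal N\times\mathbb R$ is null in the $d$-dimensional manifold $S^{d-1}\times\mathbb R$. By Lemma 6(a), the centroids $\bar z(u,p)$ with $u\in\mathcal N$ form a null subset of $\mathbb R^d$.

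Remove this subset from $A$. Since $z=\bar z(u_z,u_z\cdot z)$ by (2), we now have $u_z\notin\mathcal N$ for all $z\in A$. By Step 4 and Lemma 8, $\mu$ vanishes on the interior of every $H_z$. By Step 1, applied to the reduced set $A$, $\mu$ vanishes on $\{D<\alpha^*\}$.

That set has $P$-mass one by Lemma 6(b). Since $Q$ is a probability measure, $Q=P$. ∎

*Proof of Theorem 1(a).* If $P$ is full-dimensional, apply (b) with $Q_n=Q$.

In general, the depth of any probability measure $Q$ is positive on the relative interior of the convex hull of its support. Indeed, work in the affine hull of the support. If $D_Q(z)=0$, compactness and Fatou's lemma give a $Q$-null open halfspace with $z$ on its boundary, so $z$ is not an interior point.

Now let $L$ be the affine hull of the support of $P$. Since $D_P=0$ off $L$, the identity $D_Q=D_P$ forces $Q(L)=1$. On $L$, the measure $P$ has a log-concave density [2]. Apply (b) within $L$ if $\dim L\ge2$, and the known univariate case otherwise. ∎

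## 5. Proof of Theorem 3

(a) Put $\eta=\frac12(\frac12-\max D_P)>0$, and choose $(u_0,p_0)$ with $P(H(u_0,p_0))=1/2$. Choose a neighbourhood $U\times I$ of $(u_0,p_0)$, with $I$ an interval and $U\cap(-U)=\emptyset$, on which $|P(H(u,p))-1/2|<\eta$.

Call $H(u,p)$ *exceptional* if $(u,p)$ or $(-u,-p)$ lies in $U\times I$. Exceptional halfspaces have $P$-mass greater than $\max D_P+\eta$.

Fix an integer $M>\max(N,d)+1$. Take a real nonzero $\psi\in C_c^\infty(I)$, and put $\phi=\psi^{(M)}$. For real $a\in C_c^\infty(U)$, define $g$ through its Fourier transform:
$$\hat g(tu)=a(u)\hat\phi(t)+a(-u)\hat\phi(-t)\qquad(t\in\mathbb R,\ u\in S^{d-1}).$$
The formula is consistent under $(t,u)\mapsto(-t,-u)$, and $g$ is real. The map $a\mapsto g$ is linear and injective.

The function $\hat g$ is smooth off the origin and rapidly decreasing with all its derivatives. Near the origin, $\partial^\gamma\hat g(\xi)=O(|\xi|^{M-|\gamma|})$. So each $\xi^\beta\hat g$ is $C^{M-1}$, with integrable derivatives up to that order. Hence $g$ is smooth, and
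$$|\partial^\beta g(z)|\le C_\beta(1+|z|)^{1-M}.\tag{6}$$
Also $\int g=\hat g(0)=0$.

By the Fourier slice theorem, the projection of $g\,dz$ in direction $u$ has density $a(u)\phi(p)+a(-u)\phi(-p)$. Since $\int\phi=0$, we get $\int_Hg=0$ for every non-exceptional $H$.

Now restrict to the infinite-dimensional convex set of those $g$ for which $|g|\le f/2$ and $\|g\|_1<\eta$. Then $Q=(f+g)\,dz$ is a probability measure. It agrees with $P$ on non-exceptional halfspaces, which include all $P$-minimizing ones. It gives exceptional halfspaces mass greater than $\max D_P$. Therefore $D_Q=D_P$.

(b) Choose $k>d+1$ with $-1/(k-d)\ge s$. Let $\lambda_0,\dots,\lambda_d$ be the barycentric coordinates of a simplex $\Delta$. The halfspaces $\{\lambda_j\ge1/(d+1)\}$ cover $\mathbb R^d$. Each contains the fraction $(d/(d+1))^d\le4/9$ of the volume of $\Delta$.

Let $\chi$ be a smooth convex function that is zero on $[0,\infty)$, positive on $(-\infty,0)$, and affine near $-\infty$. Put
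$$V(z)=1+\varepsilon|z|^2+\varepsilon^{-1}\sum_j\chi(\lambda_j(z)).$$
As $\varepsilon\to0$, dominated convergence gives $V^{-k}\to\mathbf 1_\Delta$ in $L^1$. For a small fixed $\varepsilon$, the probability measure proportional to $V^{-k}dz$ therefore has maximal depth below $1/2$. So (a) applies to it with $N=2k$.

Take $g\neq0$ as in (a), with $M\ge2k+3$. By (6), $gV^k$ and its first two derivatives are $O((1+|z|)^{-2})$. Hence the Hessian of
$$(V^{-k}+tg)^{-1/k}=V\,(1+t\,gV^k)^{-1/k}$$
differs from that of $V$ by $O(t)$, uniformly on $\mathbb R^d$. The Hessian of $V$ is at least $2\varepsilon$ times the identity. For small $|t|$, the normalized densities $V^{-k}+tg$ thus have order $k$. They define distinct $s$-concave measures with the same depth. ∎

## 6. Proof of Theorem 4

We build a perturbation in a thin cylinder that can be detected only by hyperplanes meeting one of its two bases. We then build a measure for which no such hyperplane bounds a minimizing halfspace. We work with finite measures and normalize at the end.

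Write $z=(x,y)\in\mathbb R^{d-1}\times\mathbb R$, with the $y$-axis vertical. Let $C_r=\{|x|\le r,\ |y|\le1\}$. Its *bases* are the sets $\{|x|\le r,\ y=\pm1\}$. Fix an even integer $N>m$, and put
$$\sigma(y)=(1-y^2)_+^N.$$

**Step 1. A measure in the slab $|y|\le1$.**

Let $a_1=(e_1,0)$, $a_2=(-e_1,0)$ and $a_3=(0,\frac12)$. Choose affine functions $\lambda_i$ with $\sum_i\lambda_i=1$ and $\lambda_i(a_j)=\delta_{ij}$. The three halfspaces $\{\lambda_i\ge1/3\}$ cover $\mathbb R^d$, and each contains just one of the points $a_j$.

Choose $\rho\in C_c^\infty(\mathbb R^d)$ that is nonnegative, even in $x$, and positive on $C_1$. Choose it so that $f_0=\sigma\rho$ is a probability density giving mass at most $0.36$ to each of these three halfspaces. This is achieved by placing mass nearly $1/3$ close to each $a_j$.

Let $\mathcal F$ be the set of probability measures $\nu$ with a continuous density $f$ such that $|f-f_0|\le f_0/100$. Then
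$$D_\nu\le0.37\quad\text{everywhere, for all }\nu\in\mathcal F.\tag{7}$$

Every hyperplane containing the $y$-axis bisects $f_0$. By compactness, there are $S>0$ and $\delta_0\in(0,\frac12]$ with the following property. Call a hyperplane *steep* if it is vertical or has slope greater than $S$. Then
$$\nu(H)\ge0.47\quad\text{if }\nu\in\mathcal F\text{ and }\partial H\text{ is steep and meets }C_{\delta_0}.\tag{8}$$

**Step 2. Sections through a base have their centroids away from the axis.**

Consider a hyperplane that is neither horizontal nor steep and meets a base of $C_r$, where $r\le\delta_0$. It has the form
$$y=\pm(1-s\tau),\qquad\tau=u\cdot x-t,\qquad 0<s\le S,\quad|u|=1,\quad|t|\le r.\tag{9}$$
We parametrize it by $x$. On it, $1-y^2=s\tau(2-s\tau)$. So $f_0=s^NK(x)$ there, where
$$K(x)=\tau_+^N\,(2-s\tau)_+^N\,\rho\big(x,\pm(1-s\tau)\big).$$

The integrals $\int K\,dx$ and $\int\tau K\,dx$ are continuous on the compact parameter set $0\le s\le S$, $|u|=1$, $|t|\le\frac12$. They are positive there, including at $s=0$, because $\rho>0$ on $C_1$. Moreover, $\tau\ge0$ wherever $K\neq0$. Hence there are constants $c,C>0$ such that, on every hyperplane (9) and for every density $f$ from $\mathcal F$,
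$$\int\tau f\,dx\ge cs^N,\qquad\int f\,dx\le Cs^N.$$

Fix $\delta=\min(\delta_0,\,c/(4C))$. If $|t|\le\delta$ and $|x_0|\le\delta$, then $u\cdot(x-x_0)\ge\tau-2\delta$. Therefore
$$\int u\cdot(x-x_0)\,f\,dx\ge\tfrac12cs^N.\tag{10}$$

**Step 3. Two heavy clusters near the axis.**

Let $W_0$ be a measure of total mass $4$ with a smooth even density supported in $\{|x|<1,\ 1<|y|<2\}$. Every hyperplane through the origin bisects it. So there is $\eta\in(0,1)$ such that $W_0(H)\ge1.99$ whenever $\partial H$ meets $\{|x|\le\eta,\ |y|\le\eta\}$.

Fix $L>\max(1/\eta,\,1+2S)$ and put $\varepsilon=\eta\delta$. Let $W$ be the image of $W_0$ under $(x,y)\mapsto(\delta x,Ly)$. It has the following properties.

* **(W1)** $W$ is supported in $\{|x|\le\delta,\ |y|\ge L\}$, with mass $2$ on each side of the slab.
* **(W2)** $W(H)\ge1.99$ whenever $\partial H$ meets $C_\varepsilon$.
* **(W3)** A non-steep hyperplane meeting $C_\delta$ misses the support of $W$ and has $W$-mass $2$ on each side.

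For (W3), note that such a hyperplane satisfies $|y|\le1+2S\delta<L$ over $\{|x|\le\delta\}$.

**Step 4. Filling out the support.**

Take a ball $\{|z|<R\}$ containing the supports of $f_0$ and $W$. Put
$$b(z)=\kappa\,(1-y^2)^N(R^2-|z|^2)_+^N.$$
Since $N$ is even, $b$ is nonnegative, and it is positive almost everywhere in the ball. On the hyperplanes (9), we have $b\le C'\kappa s^N$. So we can fix $\kappa>0$ so small that $\int_{\mathbb R^d}b\le0.01$ and, in the setting of (10),
$$\Big|\int u\cdot(x-x_0)\,b\,dx\Big|\le\tfrac14cs^N.\tag{11}$$
For $\nu\in\mathcal F$, define
$$Q_\nu=\nu+W+b\,dz.$$

**Step 5. Excluding the hyperplanes that meet a base.**

Call a halfspace *exceptional* if its boundary is not horizontal and meets a base of $C_\varepsilon$. We show that no exceptional halfspace is minimizing for $Q=Q_\nu$ at any point.

First we bound $D_Q$ at a point $z_0=(x_0,y_0)$.

* If $|x_0|>\delta$, a vertical halfspace through $z_0$ misses $W$. So $D_Q(z_0)\le1.01$.
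* If $|y_0|>1$, a horizontal halfspace gives $D_Q(z_0)\le2.01$.
* If $z_0\in C_\delta$, take a $\nu$-minimizing halfspace at $z_0$. By (7) and (8), its boundary is not steep. By (W3), $D_Q(z_0)\le0.37+2+0.01=2.38$.

Thus $D_Q\le2.38$ everywhere.

Suppose an exceptional halfspace $H$ is minimizing at $z_0$. By (W2), $D_Q(z_0)=Q(H)\ge1.99$, so $|x_0|\le\delta$. If $\partial H$ were steep, (8) and (W2) would give $Q(H)\ge2.46$, which is impossible.

So $\partial H$ has the form (9) with $|t|\le\varepsilon$, and it misses the support of $W$. By (10) and (11), the density $q$ of $Q$ satisfies
$$\int u\cdot(x-x_0)\,q\,dx\ge\tfrac14cs^N>0$$
on $\partial H$. Since $q$ is continuous with compact support, this contradicts (2).

Consequently, $D_{Q_\nu}$ depends only on the $Q_\nu$-masses of non-exceptional halfspaces.

**Step 6. The invisible perturbations.**

Let $g_0\in C_c^\infty(\{|x|<\varepsilon\})$ be orthogonal to all polynomials of degree at most $2N+1$, with $|g_0|\le\frac1{100}\min_{C_1}\rho$. Such functions form an infinite-dimensional convex set. Put
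$$g(x,y)=g_0(x)\,\sigma(y).$$
Then $\nu=(f_0+g)\,dz$ belongs to $\mathcal F$.

Let $H$ be non-exceptional. We claim that $\int_Hg=0$. If $\partial H$ is horizontal or misses $C_\varepsilon$, this follows from $\int g_0=0$.

Otherwise, $\partial H$ strictly separates the two bases of $C_\varepsilon$. It is then the graph of an affine function $\ell$ with $|\ell(x)|<1$ for $|x|\le\varepsilon$. Therefore
$$\int_Hg=\pm\int g_0(x)\Big(\int_{-1}^{\ell(x)}(1-y^2)^N\,dy\Big)dx=0,$$
because the inner integral is a polynomial in $x$ of degree at most $2N+1$.

By Step 5, all the resulting measures $Q_\nu$ have the same depth. They have $C^{N-1}$ densities and support $\{|z|\le R\}$. They also have the same moments up to order $2N+1$, including the same total mass. Dividing by that mass proves Theorem 4. ∎

## 7. Proof of Corollary 5

The gnomonic projection identifies an open hemisphere of $S^d$ with $\mathbb R^d$. It maps the traces of closed hemispheres to closed halfspaces, to $\emptyset$, or to $\mathbb R^d$. For a measure carried by the open hemisphere, $ahD$ equals the halfspace depth of the projected measure on that hemisphere, and vanishes elsewhere (compare [15, Theorem 1]). So (c) follows from Theorem 4.

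(a) Let $P$ be uniform on the body $K$, and suppose $ahD_Q=ahD_P$. This function is positive in the interior of $K$ and zero off $K$. Let $\Gamma\subset\mathbb R^{d+1}$ be the closed convex cone generated by the support of $Q$.

Suppose $\Gamma$ lay in a hyperplane $v^\perp$. Adding a multiple of $v$ to the normal of a hemisphere would then not change its $Q$-mass. So $ahD_Q$ would be constant off $v^\perp$, which is false. Hence $\Gamma$ has nonempty interior.

If $ahD_Q(x)=0$, compactness and Fatou's lemma give a unit vector $u$ with $u\cdot x\ge0$ and $Q\{z:u\cdot z>0\}=0$. Then $x\notin\operatorname{int}\Gamma$. It follows that $\Gamma\cap S^d\subset K$, so $Q$ is carried by $K$.

The projection of $P$ has density proportional to $(1+|z|^2)^{-(d+1)/2}$ on a convex body. The function $(1+|z|^2)^{(d+1)/(2k)}$ has positive definite Hessian when $k=d+1$. It therefore remains convex on that body for some $k>d+1$. So the projected measure is admissible and compactly supported, and Theorem 1(b) gives $Q=P$.

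(b) Choose a great sphere that bisects $P$, and a gnomonic chart in which it appears as a hyperplane $\partial H(u_0,p_0)$. Construct $g\neq0$ as in Section 5, using a small neighbourhood of $(u_0,p_0)$ and $M\ge d+2$. Lift $g\,dz$ to a signed measure $\mu$ on the open hemisphere.

By (6), $\mu$ has a bounded spherical density. It has total mass zero. It also gives mass zero to every hemisphere, except possibly those close to the two chosen hemispheres of $P$-mass $1/2$.

As in Section 5, for small $|t|$ the measure $P+t\mu$ is a probability measure with the same angular depth as $P$. Since $\mu$ is nonzero and carried by an open hemisphere, its odd part is nonzero. ∎
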